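\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,enumerate,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\mult}{\operatorname{mult}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\defn}[1]{{\bf #1}}

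\begin{document}
\title{Uniform expansion in groups of birational transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a spectral gap with a power saving for finite sets of bounded-degree birational transformations of a complex variety of any dimension, cosets of solvable groups being the only obstruction. We also bound from below the expansion of finite subsets of the variety.
\end{abstract}

\maketitle

\section{Introduction}
Let $X\subseteq\P^e$ be an irreducible complex projective variety of dimension $n\geq1$, and let $\Bir(X)$ be its group of birational transformations. For $X=\P^n$ this is the Cremona group, which contains $\Aut(\C^n)$. Say that $g\in\Bir(X)$ has \emph{degree at most $d$} if $g$ and $g^{-1}$ are given by forms of degree at most $d$. We ask by how much a finite set $F$ of such maps must enlarge a finite set, when it acts either on $X$ or on $\Bir(X)$ itself.

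Bays and Zou \cite{BZ} studied this higher-dimensional Elekes-Szabó problem for $\Aut(\C^2)$ acting on $\C^2$. If $|A|^\varepsilon\leq|F|\leq|A|^{1/\varepsilon}$ and $A$ does not concentrate on a curve, they obtain $|F*A|\geq|A|^{1+\eta}$ for an unspecified $\eta>0$, unless $F$ concentrates on a coset of a nilpotent group. Their proof rests on Jung's amalgam decomposition, and they point out that it does not reach $\Bir(\P^2)$.

In this paper $X$ is arbitrary, and $F$ may be far smaller than the set it acts on. Solvable groups have F\o lner sets, so we must now allow for them as obstructions. We show that there are no others.

\begin{definition}
For a finitely supported probability measure $\mu$ on $\Bir(X)$, let $\beta(\mu)$ be the largest mass of a coset of a solvable subgroup of derived length at most $2n$. A finite non-empty set $F$ is \emph{$M$-unsolvable} if its uniform measure has $\beta\leq1/M$.
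\end{definition}

Let $\lambda$ denote the left regular representation of a discrete group.

\begin{theorem}\label{t:gap}
For all $X$ and $d$ there are $C,\eta>0$ such that every finitely supported probability measure $\mu$ on the elements of $\Bir(X)$ of degree at most $d$ satisfies
\[\beta(\mu)\leq\|\lambda(\mu)\|\leq C\beta(\mu)^\eta.\]
\end{theorem}

\begin{corollary}\label{c:growth}
For all $X$ and $d$ there are $c,\eta>0$ such that if $F\subseteq\Bir(X)$ is $M$-unsolvable and consists of maps of degree at most $d$, then
\[|FB|\geq cM^\eta|B|\quad\text{for every finite }B\subseteq\Bir(X).\]
In particular $|F^k|\geq(cM^\eta)^k$ for all $k$.
\end{corollary}

Nothing is assumed about the size of $B$ or the degrees of its elements. For the action on points, write $F*A$ for the set of those $g(a)$, with $g\in F$ and $a\in A$, which are defined.

\begin{theorem}\label{t:points}
For all $X$ and $d$ there are $C,\eta>0$ such that the following holds. Let $M\geq3$, and let $F\subseteq\Bir(X)$ and $A\subseteq X$ be finite and non-empty, with
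\begin{enumerate}[(i)]
\item $F$ an $M$-unsolvable set of maps of degree at most $d$,
\item $|A\cap V|\leq|A|/M$ for every hypersurface $V\not\supseteq X$ of degree at most $C$,
\item $(\log M)^2\geq C\log|A|\log\log|A|$.
\end{enumerate}
Then $|F*A|\geq|A|\exp\big(\eta(\log M)^2/\log|A|\big)$.
\end{theorem}

For $M=|A|^\varepsilon$ the bound is $|A|^{1+\eta\varepsilon^2}$, and (iii) allows $|F|$ to be as small as $\exp((\log|A|)^{1/2+o(1)})$. We expect that the gain is really $M^\eta$ and that (iii) is unnecessary, but we do not prove this. Nor do we analyse sets inside solvable groups, where \cite{BZ} has finer information for $\Aut(\C^2)$.

The closest precedents for Theorem~\ref{t:gap} concern linear groups. The product theorems \cite{BGT,PS} give growth of $F^3$. Becker and Breuillard \cite{BB} prove a uniform gap, bounding $\|\lambda(\mu)\|$ away from $1$. They ask whether a norm bounded away from $0$ already forces mass on an amenable coset, and Breuillard and Jacobé de Naurois \cite{BJ} confirm this for free groups. Theorem~\ref{t:gap} is a non-linear statement of this ``one percent'' kind, with polynomial bounds.

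The main difficulty is that a bounded-degree family usually generates an infinite-dimensional group. In place of Jung's theorem we prove a dichotomy, Theorem~\ref{t:dich}: if such a group preserves no fibration, then either it is algebraic or it uniformly expands the degrees of curves. Algebraic groups are handled by heights in Section~\ref{s:alg}. Section~\ref{s:near} passes from curves to points, and Section~\ref{s:main} removes fibrations by induction.

\section{Families and measures}\label{s:setup}
A \defn{family} on $X$ is a smooth irreducible affine variety $Y$ with a birational map $(y,x)\mapsto(y,g_yx)$ of $Y\times X$ which restricts to an isomorphism between open sets meeting every fibre over $Y$. Products and inverses of families are families, and $Y^m$ denotes the family $g_{y_1}\cdots g_{y_m}$. Put
\[G(Y):=\langle g_y^{-1}g_{y'}:y,y'\in Y\rangle.\]
The family is \defn{symmetric} if it contains the identity and has an involution $y\mapsto\bar y$ with $g_{\bar y}=g_y^{-1}$. A subgroup of $\Bir(X)$ is \defn{primitive} if it preserves no subfield of the function field of transcendence degree strictly between $0$ and $n$.

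\begin{remark}\label{r:laws}
The group $G(Y)$ has derived length at most $s$ if and only if certain words, viewed as families over powers of $Y$, are identically trivial. This can be tested at a generic point. So it is unaffected by shrinking $Y$. Moreover, once the family is spread out over a finitely generated domain, it passes from the generic fibre to all specialisations.
\end{remark}

For a unitary representation $\pi$, write $\pi(\mu)=\E_{g\sim\mu}\pi(g)$. Recall that $\|\lambda(\mu)\|$ is the same in any group containing $\supp\mu$, and does not decrease under homomorphisms. We also use Schur's test: a non-negative matrix with row sums at most $1$ and column sums at most $\delta$ has norm at most $\sqrt\delta$.

\begin{lemma}\label{l:comm}
Let $g_1,\dots,g_4$ be independent with law $\mu$, and let
\[c=c(g_1,\dots,g_4):=(g_4^{-1}g_1g_3^{-1}g_4)(g_2^{-1}g_3g_1^{-1}g_2).\]
Then $\E\langle\pi(c)\xi,\xi\rangle\geq\|\pi(\mu)\xi\|^8$ for every unit vector $\xi$.
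\end{lemma}
\begin{proof}
Let $P=\pi(\mu)$ and $T=\E_{g_2}\pi(g_2^{-1}g_3g_1^{-1}g_2)$. The left side equals $\E\|T\xi\|^2\geq|\E\langle T\xi,\xi\rangle|^2$, and
\[\E\langle T\xi,\xi\rangle=\E\|P^*\pi(g_2)\xi\|^2\geq\|P^*P\xi\|^2\geq\|P\xi\|^4.\qedhere\]
\end{proof}

\subsection{The ultrapower}
As in \cite{Hr,BDZ,BZ}, we use an ultrapower $\K=\C^{\mathcal U}$, which as a field is isomorphic to $\C$. A variety $X$ over $\K$ is an ultraproduct of complex varieties $X_i$ of bounded complexity. Over $\K$, all finite sets, measures, vectors and norms are understood internally, and $\lambda$ refers to the groups $\Bir(X_i)$.

Fix an infinite $M\in\R^{\mathcal U}$. A non-negative number is \defn{small} if it is at most $M^{-c}$ for some standard $c>0$, and \defn{large} otherwise. An internal set of small numbers has small supremum. Fix also a possibly infinite integer $\ell\geq1$ with
\begin{equation}\label{e:ell}
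\ell\log(\ell\log M)=o(\log M),
\end{equation}
and call $\alpha$ \defn{very large} if $\alpha^\ell$ is large. Positive constants and $1/(\ell\log M)$ are very large.

A probability measure on an irreducible variety is \defn{wgp} (in weak general position) if every proper subvariety has small mass. This is preserved by finite products and dominant images.

The group $\Bir(X)$ permutes the local subrings of the function field. Identify a point $a$ with its local ring, so that $ga$ has its usual meaning when $g$ is a local isomorphism at $a$. From now on $\pi$ is the resulting permutation representation.

\begin{definition}
Let $Y$ be a family on $X$ over $\K$, with a wgp measure $\mu$. It is \defn{non-expanding} if one of the following holds, for some countable algebraically closed field of definition $k_0$.
\begin{itemize}
\item[(G)] $\|\lambda(\mu)\|$ is large.
\item[(P)] $\|\pi(\mu)\xi\|$ is very large for some unit vector $\xi\geq0$ supported on at most $M^\ell$ points of $X$, each generic over $k_0$.
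\end{itemize}
\end{definition}

\begin{remark}\label{r:delete}
Let $U\subseteq Y\times X$ be dense, open and defined over $k_0$. For generic $a$, the set $\{y:(y,a)\notin U\}$ has small mass. So by Schur's test, deleting the terms with $(y,a)\notin U$ changes $\pi(\mu)\xi$ by a vector of small norm. In particular we may shrink $Y$ and change the model of $X$.
\end{remark}

\section{Algebraic groups}\label{s:alg}
Let $S\leq\SL_r$, $r\geq2$, be a connected simple algebraic group over $\Q$ which is irreducible on $\C^r$. Constants $C,c>0$ in this section depend only on $S$.

\begin{proposition}\label{p:linear}
There is $C$ with the following property. If a finitely supported probability measure $\mu$ on $S(\C)$ gives mass at most $\delta$ to every hypersurface of degree at most $C$ not containing $S$, then $\|\lambda(\mu)\|\leq C\delta^{1/C}$.
\end{proposition}

Like \cite{BB}, we combine the product formula with the height gap theorem. Let $k$ be a number field, and give its places $v$ the weights $w_v=[k_v:\Q_v]/[k:\Q]$. The norms of volume one on $k_v^r$ (Euclidean, Hermitian or ultrametric, as appropriate) form a complete CAT(0) space with metric $d_v$, namely the symmetric space or building of $\SL_r(k_v)$. An \defn{adelic point} $o=(o_v)$ is a choice of such norms, standard for almost all $v$. Put $d=\sum w_vd_v$.

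Given $o$, let $h(g)=\sum w_v\log\|g\|_v$, using operator norms for $o_v$. On $\SL_r(k)$ the function $h$ is subadditive and comparable to $d(go,o)$, and $1\leq\|g^{-1}\|_v\leq\|g\|_v^{r-1}$.

\begin{fact}[\cite{Br}]\label{f:height}
If a finite set $T\subseteq\SL_r(k)$ generates a group which is not virtually solvable, then $\lim_m\frac1m\sum_vw_v\log\max_{g\in T^m}\|g\|_v\geq c$, where $c>0$ depends only on $r$.
\end{fact}

The limit does not depend on $o$, so $\sum_{u\in T}h(u)\geq c$ for every $o$.

\begin{lemma}\label{l:orth}
There is a constant $R$ with the following property. Let $\rho\geq1$, and let $\nu$ be a probability measure on $\{u\in\SL_r(k):d(uo,o)\leq\rho\}$ giving mass at most $\delta$ to each linear hyperplane of matrices. If $d(ao,o)\geq R\rho$, then $\|\lambda(\nu)^*\lambda(a)\lambda(\nu)\|\leq C\sqrt\delta$.
\end{lemma}
\begin{proof}
Let $N=2r^3$, and let $u_1,\dots,u_N\in\supp\nu$ be such that any $r^2$ of them are linearly independent. We claim that for all $\gamma\in\SL_r(k)$,
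\begin{equation}\label{e:drift}
\tfrac1N\textstyle\sum_ih(au_i\gamma)\geq h(\gamma)+\tfrac12h(a)-C\rho.
\end{equation}
At a place $v$, the linear map $u\mapsto au\gamma$ on matrices has norm $\|a\|_v\|\gamma\|_v$, as one sees from $u$ of rank one. For a set $I$ of $r^2$ indices, let $\det u_I$ be the determinant of the basis $(u_i)_{i\in I}$, and put
\[e_{I,v}=\log C_v+\textstyle\sum_{i\in I}\log\|u_i\|_v-\log|\det u_I|_v,\]
with $C_v=C$ at infinite places and $C_v=1$ otherwise. Conjugation has determinant one on matrices, so Hadamard's inequality holds for every $o_v$. It gives $e_{I,v}\geq0$ and, with Cramer's rule,
\[\max_{i\in I}\log\|au_i\gamma\|_v\geq\log\|a\|_v+\log\|\gamma\|_v-e_v,\qquad e_v:=\textstyle\sum_Ie_{I,v}.\]
So this lower bound holds for all but at most $r^2$ indices $i$. For the others, use $\|au_i\gamma\|_v\geq\|\gamma\|_v\|au_i\|_v^{1-r}$. The product formula gives $\sum w_ve_v\leq C\rho$, and summing over $i$ and $v$ proves \eqref{e:drift}.

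Thus, for $R$ large, the set of $u\in\supp\nu$ with $h(au\gamma)\leq h(\gamma)+\max_{\supp\nu}h$ contains no such $N$-tuple. It is therefore covered by $C$ hyperplanes, and has mass at most $C\delta$. The same holds for $a^{-1}$. Split the transitions $\gamma\mapsto\gamma'=u'^{-1}au\gamma$ according to whether $h(\gamma')\leq h(\gamma)$. The first part has column sums at most $C\delta$, and the second has row sums at most $C\delta$. Now apply Schur's test.
\end{proof}

The next lemma is an adelic inequality of Kolmogorov-Rogozin type.

\begin{lemma}\label{l:LO}
Let $s_j,s_j'\in\SL_r(k)$ for $1\leq j\leq p$. There are adelic points $o_j$, with $o_j$ depending only on $o$ and the first $j$ pairs, such that if all points $t_p\cdots t_1o$ with $t_j\in\{s_j,s'_j\}$ lie in a ball of radius $\rho$, then
\[\textstyle\sum_jd(s_jo_{j-1},s_j'o_{j-1})\leq C\sqrt p\,\rho.\]
\end{lemma}
\begin{proof}
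Work at one place. Let $x_j=t_j\cdots t_1o$, with independent fair choices of the $t_j$. Then $\sigma_j=\inf_z\E\, d(z,x_j)$ is non-decreasing in $j$. Let $b_j$ be the least integer power of $2$ which is at least $\sigma_j$, or $0$ if $\sigma_j=0$. Let $o_j$ minimise
\[f_j(z)=\E\sqrt{d(z,x_j)^2+b_j^2},\]
so that $b_j\leq f_j(o_j)\leq2b_j$. The points $z=s_j^{-1}o_j$ and $z'=s_j'^{-1}o_j$ have mean distance at most $4b_j$ from $x_{j-1}$, so they lie within $6b_j$ of $o_{j-1}$. Hence
\[\Delta_j:=d(s_jo_{j-1},s'_jo_{j-1})\leq d(z,o_{j-1})+d(z',o_{j-1})\leq12b_j.\]

Suppose $b_j=b_{j-1}=b>0$. Along a geodesic in a CAT(0) space we have $(d^2)''\geq2$, so $(\sqrt{d^2+b^2})''\geq b^2(d^2+b^2)^{-3/2}$. Also $x_{j-1}$ is within $4b$ of $o_{j-1}$ with probability at least $\frac12$. Therefore
\[f_j(o_j)=\tfrac12\big(f_{j-1}(z)+f_{j-1}(z')\big)\geq f_{j-1}(o_{j-1})+c\Delta_j^2/b.\]
By telescoping and Cauchy-Schwarz, the indices with $b_j=b$ contribute at most $C\sqrt p\,b$ to $\sum\Delta_j$. Summing over $b$ gives $\sum\Delta_j\leq C\sqrt p\,\sigma_p$. The weighted sum of the $\sigma_p$ over all places is at most $\rho$.
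\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:linear}]
Let $\alpha=\|\lambda(\mu)\|/2$, and choose a finitely supported unit vector $\xi\geq0$ with $\|\lambda(\mu)^*\xi\|\geq\alpha$. Distinctness of matrices, and the property that a subset of $\supp\mu$ lies on no hypersurface as in the statement, are open conditions. So we may specialise all entries into a number field $k$. Suppose for a contradiction that $\delta$ is below a sufficiently high constant power of $\alpha$.

The \emph{width} of a finite set $T$ is $\inf_o\max_{g,g'\in T}d(go,g'o)$. Let $m$ be a large constant and $q=\alpha^{-O_m(1)}$ an integer, both specified below. Write $q\mu=\mu_1+\dots+\mu_q$, where $\mu_i$ is a probability measure bounded by $q\mu-\sum_{j<i}\mu_j$ whose support has least possible width. Put $\zeta_i=\lambda(\mu_i)^*\xi$. Since
\[\alpha^2q^2\leq\big\|\textstyle\sum_i\zeta_i\big\|^2\leq2\sum_i\big\langle\zeta_i,\sum_{j\geq i}\zeta_j\big\rangle,\]
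there is $i$ such that $\theta=\frac1q\sum_{j\geq i}\mu_j$ satisfies $\|\lambda(\theta)\zeta_i\|\geq\alpha^2/2$. Let $\rho_0$ be the width of $\supp\mu_i$, and choose $o$ witnessing width at most $\rho:=\rho_0+1$.

Let $\omega$ be the image of $\theta^{\otimes2m}$ under $g_{2m}^{-1}g_{2m-1}\cdots g_2^{-1}g_1$. By the spectral theorem,
\[\iint\langle\lambda(a)\zeta_i,\lambda(a')\zeta_i\rangle\,d\omega(a)\,d\omega(a')=\|\lambda(\omega)\zeta_i\|^2\geq(\alpha^2/2)^{4m}=:2\alpha_1.\]
Fix $g_0\in\supp\mu_i$, and apply Lemma~\ref{l:orth} to the law $\nu$ of $g^{-1}g_0$, $g\sim\mu_i$. When $d(ao,a'o)\geq R\rho$, the integrand is at most $C\sqrt{q\delta}\leq\alpha_1$. So $ao$ lies in some fixed ball of radius $R\rho$ for a set of $a$ of $\omega$-mass at least $\alpha_1$.

Apply Cauchy-Schwarz once in each of the $2m$ variables. For a set of tuples $(g_j,g'_j)_{j\leq2m}$ of $\theta^{\otimes4m}$-mass at least $\alpha_2:=\alpha_1^{4^m}$, all $4^m$ resulting words send $o$ into this ball. By Lemma~\ref{l:LO}, each such tuple has an odd $j$ with $d(g_jo_{j-1},g'_jo_{j-1})\leq C\rho/\sqrt m$. Choose the most popular $j$ and fix suitable values of all variables except $g_j$. Since $o_{j-1}$ does not depend on $g_j$, we obtain a set of $\theta$-mass at least $\alpha_2/m$ and width at most $C\rho/\sqrt m$. Take $q=\lceil m/\alpha_2\rceil$. Then the choice of $\mu_i$ gives $\rho_0\leq C(\rho_0+1)/\sqrt m$, so $\rho_0\leq C/\sqrt m$.

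By the theorems of Jordan and Mal'cev, the virtually solvable subgroups of $\SL_r(\C)$ satisfy a common law in two letters. It fails in $S$, which contains a free group. As $q\delta<1$, we can choose successively $u_1,u_2\in\supp\nu$ violating this law. For a suitable base point they have $h(u_1)+h(u_2)\leq C/\sqrt m$. For large $m$ this contradicts Fact~\ref{f:height}.
\end{proof}

\begin{corollary}\label{c:alg}
Let $\mu$ be a wgp measure on a connected non-solvable algebraic group $G$ over $\K$. Let $J$ be a closed subgroup containing no non-trivial connected normal subgroup of $G$. Then $\mu$ has small norm on $\ell^2(G/J)$.
\end{corollary}
\begin{proof}
Induct on $\dim J$. If $J$ is finite, then $\ell^2(G/J)$ embeds in $\ell^2(G)$. Apply Proposition~\ref{p:linear} to a simple adjoint quotient of $G$, acting on its Lie algebra.

Otherwise the normaliser $J'$ of $J^0$ is a proper subgroup. For unit vectors $\xi,\xi'\geq0$, we have
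\[(\E\langle g\xi,\xi'\rangle)^2\leq\E\langle g(\xi\otimes\xi),\xi'\otimes\xi'\rangle.\]
Pairs of points with different images in $G/J'$ have stabilisers of dimension less than $\dim J$, so their contribution is small by induction. Writing $\xi_z$ for the restriction to the fibre over $z\in G/J'$, the other pairs contribute at most $\sum_{z,z'}\|\xi_z\|^2\|\xi'_{z'}\|^2\mu\{g:gz=z'\}$. This is small by wgp.
\end{proof}

\section{Primitive groups}\label{s:prim}
Here we work over $\C$. Let $\mathcal N$ be the direct limit of the real Néron-Severi spaces of the smooth projective models $X'\to X$. The group $\Bir(X)$ acts on $\mathcal N$ by pullback. Write $D\geq D'$ if $D-D'$ is pseudo-effective. The hyperplane class $H$ is big, so each class lies between two multiples of $H$.

\begin{theorem}\label{t:dich}
Let $Y$ be a symmetric family with $G=G(Y)$ primitive. Then either $G$ is a connected algebraic group, or there are $m,N$ such that
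\[g_{y_1}^*H+\dots+g_{y_N}^*H-2NH\]
is big for general $y_1,\dots,y_N\in Y^m$.
\end{theorem}

We use the following results.

\begin{fact}[\cite{Weil}; see also \cite{RUS}]\label{f:weil}
If $Y$ is symmetric and the images of the $Y^m$ in $\Bir(X)$ have bounded dimension, then $G(Y)$ is a connected algebraic group acting birationally and faithfully, and $Y\to G(Y)$ is a morphism.
\end{fact}

\begin{fact}\label{f:curves}
Let $X'$ be smooth and projective of dimension $n$.
\begin{enumerate}[(a)]
\item \cite{BDPP} A class which is not pseudo-effective is negative on some covering family of irreducible curves.
\item \cite{MM}, \cite[II.5.8]{Ko} If $D$ is nef and $\Gamma$ is an irreducible curve with $K_{X'}\cdot\Gamma<0$, then through each point of $\Gamma$ there is a rational curve $R$ with $D\cdot R\leq2n(D\cdot\Gamma)/(-K_{X'}\cdot\Gamma)$.
\item \cite[II.3.11]{Ko} The tangent bundle is nef on any rational curve through a generic point.
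\end{enumerate}
\end{fact}

Call a class \defn{free} if it is $\varphi^*\cO(1)$ for a morphism $\varphi$ from a model $X'$ to a projective space.

\begin{lemma}\label{l:env}
Let $Y$ be a family and $D=\varphi^*\cO(1)$ a free class. There are a model $X''\to X'$ and a line bundle $\cL$ on $Y\times X''$, with sections defining $(y,x)\mapsto\varphi(g_yx)$ and not all vanishing on any fibre, such that the common class $D^Y$ of the restrictions $\cL_y$ has these properties:
\begin{enumerate}[(a)]
\item $D^Y$ is nef, and $D^Y\geq g_y^*D$ for all $y$;
\item for each $\varepsilon>0$ and all large $N$, general $y_1,\dots,y_N$ satisfy $\frac1N\sum g_{y_i}^*D\geq D^Y-\varepsilon H$.
\end{enumerate}
\end{lemma}
\begin{proof}
On the smooth variety $Y\times X'$, the map is given by sections of a line bundle whose base locus is the indeterminacy locus. This has codimension at least $2$ and contains no fibre. Let $\mathfrak a$ be the sum over $y$ of the base ideals on the fibres. The sections lie in $\mathfrak a\cO_{Y\times X'}$. Make $\mathfrak a$ invertible on a model $X''$, and divide by it to get $\cL$.

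No point of $X''$ lies in all the new base schemes $Z_y$, and (a) follows. For general $y$, a divisorial component of $Z_y$ would be one of the finitely many exceptional divisors of $X''\to X'$, and none of these lies in a general $Z_y$. So $Z_y$ has codimension at least $2$.

Let $H'$ be ample on $X''$. By generic flatness, $h^0(\cO_{Z_y}(qH'))=O(q^{n-2})$ uniformly for general $y$. So for some $q=O(\sqrt N)$, a non-zero section $s$ of $qH'$ vanishes on all the schemes $Z_{y_i}$. By a dimension count, each point of $X''$ lies in at most $n$ of them. Hence $s^n$ lies in the product of their ideals. This says that $\sum_i(D^Y-g_{y_i}^*D)\leq nqH'$, which gives (b).
\end{proof}

A \defn{degree} is a linear form $\tau$ on $\mathcal N$ which is non-negative on pseudo-effective classes and has $\tau(H)>0$. By the lemma,
\begin{equation}\label{e:sup}
\tau(D^Y)=\sup_y\tau(g_y^*D).
\end{equation}
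This quantity is additive in the free class $D$, because one tuple satisfies (b) for two classes at once.

\begin{proof}[Proof of Theorem~\ref{t:dich}]
Suppose that neither conclusion holds. In particular $n\geq2$. Put $H_m=H^{Y^m}$. Fix a $|\C|^+$-saturated algebraically closed field $\Omega\supseteq\C$, and call a point of $X(\Omega)$ generic if it is so over $\C$.

\emph{Step 1: there is a $G$-invariant degree.} By Lemma~\ref{l:env}(b), $H_m\geq4H$ fails for every $m$. So by (a), the convex hull of $\{g^*H:g\in G\}$ misses the convex set $\{D\geq4H\}$, which has $5H$ in its algebraic interior. The Hahn-Banach theorem gives a degree $\tau_0$ with $\tau_0(g^*H)\leq4\tau_0(H)$ for all $g\in G$. For free $D$, put
\[\tau(D)=\sup_{g\in G}\tau_0(g^*D)=\lim_m\tau_0(D^{Y^m}).\]
This is finite, additive, monotone and $G$-invariant. Free classes generate the Néron-Severi group of each model, so $\tau$ extends to a $G$-invariant degree. Normalise it by $\tau(H)=1$. By \eqref{e:sup}, $\tau(H_m)=1$.

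The functions $f$ with $\tau(f^*\cO(1))=0$ form a $G$-invariant subfield of $\C(X)$. It contains no transcendence basis, since $\tau$ is positive on big classes. By primitivity, it is $\C$.

\emph{Step 2: there is $c>0$ with $\tau(-K_{X'})\geq c$ for every model $X'$.} For generic $x$, the closures of $\{g_yx:y\in Y^m\}$ are irreducible and increase with $m$, so they stabilise at some $O(x)$. We have $O(gx)=O(x)$ for $g\in G$. The Chow coordinates of $O(x)$ are therefore invariant functions, hence constant, and so $O(x)=X$.

By Fact~\ref{f:weil}, the image of $Y^m$ has dimension greater than $n$ for large $m$. Translate $Y^m$ by the inverse of a general member, to get a family $Y'$ in $G$ with $g_{y_0}=\mathrm{id}$. Each $v\in T_{y_0}Y'$ gives a rational vector field $\vartheta_v$ on $X$. By generic smoothness, these span the tangent space at a generic point, and they form a $\C$-vector space of dimension greater than $n$. So two $n$-fold wedge products of them have a non-constant ratio $f$. Put $c=\tau(f^*\cO(1))>0$.

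Embed $X'$ by a very ample class $D$, with coordinates $x_j$. Apply Lemma~\ref{l:env} to $Y'$ and $D$, obtaining $p:X''\to X'$ and sections $F_j$ of $\cL$. At $y_0$ we have $F_j=\sigma x_j$, where $\sigma$ is a regular section of $\mathcal E=\cL_{y_0}\otimes p^*\cO(-1)$. By \eqref{e:sup} and invariance, $\tau(\mathcal E)=0$. In local trivialisations,
\[\vartheta_v(x_j/x_i)=\partial_v(F_j/F_i)=\frac{x_i\,\partial_vF_j-x_j\,\partial_vF_i}{\sigma x_i^2}.\]
So $\sigma\vartheta_v$ is a regular section of $p^*T_{X'}\otimes\mathcal E$. Thus $f$ is a ratio of two sections of $-p^*K_{X'}+n\mathcal E$, and applying $\tau$ proves the claim.

\emph{Step 3: some rational curves have $G$-orbits of bounded degree.} Let $X_m$ be a model carrying $H_m$. By Step 2, $K_{X_m}+\frac c2H_m$ is not pseudo-effective. By Fact~\ref{f:curves}(a,b), through a fixed generic point there is a rational curve $R$ with $H_m\cdot R\leq T:=4n/c$. Intersection with the strict transforms of a curve through a generic point is a degree. So $\deg gR\leq T$ for all $g$ in the family $Y^m$.

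Each of these conditions on $R$ is constructible. By saturation, the set $\mathcal S$ of rational curves over $\Omega$ which contain a generic point and satisfy $\deg gR\leq T$ for all $g\in G$ is non-empty. It is invariant under $G$ and $\Aut(\Omega/\C)$. By \eqref{e:sup}, $H_m\cdot R\leq T$ for all $R\in\mathcal S$ and all $m$.

The last two steps adapt arguments of Campana \cite{Ca} and Kollár-Miyaoka-Mori \cite{KMM}.

\emph{Step 4: these curves connect $X$.} A \emph{path} consists of a generic point $x_0$, curves $R_i\in\mathcal S$ through $x_{i-1}$, and points $x_i$ generic on $R_i$ over all the preceding data, for $1\leq i\leq r$. Its \emph{locus} is the locus of $x_r$ over the algebraic closure of $\C(x_0)$. Choose a path whose locus $Z$ has maximal dimension. This dimension is positive.

Prolonging a path can only enlarge its locus. Prolonging ours independently of $x_0$ over $x_r$, we see that every path from $x_r$ has locus inside $Z$. As $x_r$ is conjugate to $x_0$, one of these loci has dimension $\dim Z$, and so equals $Z$. Thus each generic $x$ has a greatest locus $Z(x)$, which is defined over $\C(x)$, and $Z(x_r)=Z(x_0)$.

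Since $Z(gx)=gZ(x)$, the field of definition of $Z(x)$ gives a $G$-invariant subfield of $\C(X)$. Its transcendence degree is less than $n$, because $x_r$ is not algebraic over the field of definition of $Z$. So the subfield is $\C$, and $Z=X$.

\emph{Step 5: conclusion.} Represent $H_m$ by a line bundle on $X_m$, and let $s\neq0$ be a section of $qH_m$ defined over $\C(x_0)$. Its generic multiplicity along $R_i$ is $m_i:=\mult_{x_i}s$. Its $m_i$-jet is a non-zero section of $\mathrm{Sym}^{m_i}\Omega^1_{X_m}\otimes qH_m$ on the normalisation of $R_i$, vanishing to order at least $m_{i-1}-m_i$ above $x_{i-1}$. By Fact~\ref{f:curves}(c), this bundle is a sum of line bundles of degree at most $qT$. So $m_{i-1}\leq m_i+qT$.

As $Z=X$, we have $m_r=0$, whence $\mult_{x_0}s\leq qrT$. Therefore $h^0(qH_m)\leq\binom{\lfloor qrT\rfloor+n}n$, and $H_m^n\leq(rT)^n$. By monotonicity of intersections of nef classes, the graph of any $g\in G$ has degree $(H+g^*H)^n\leq(2rT)^n$. So these graphs lie in finitely many Chow varieties, and $G$ is algebraic by Fact~\ref{f:weil}. This is a contradiction.
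\end{proof}

Return to $\K$. A family $Y$ over $k_0$ \defn{expands curves} if there are $N$ and a dense open $U\subseteq Y^N\times X$ over $k_0$ with the following property. For $(y_1,\dots,y_N,a)\in U$, the $g_{y_i}$ are local isomorphisms at $a$, and
\[\textstyle\sum_i\deg g_{y_i}\Gamma\geq2N\deg\Gamma\]
for every irreducible curve $\Gamma\ni a$, including internal curves of infinite degree.

\begin{corollary}\label{c:curves}
If $Y$ is symmetric and $G(Y)$ is primitive and not algebraic, then some $Y^m$ expands curves.
\end{corollary}
\begin{proof}
Consider the closure of $\{(y_1,\dots,y_N,x,g_{y_1}x,\dots,g_{y_N}x)\}$ in $(Y^m)^N\times X^{N+1}$. By Theorem~\ref{t:dich} and semicontinuity, a power of $\cO(-2N,1,\dots,1)$ has a non-zero section on its generic fibre over $(Y^m)^N$. We may take the section over $k_0$ and spread it over an open subset of the base. Let $U$ be the set where it is non-zero and the maps are local isomorphisms. The bundle has non-negative degree on the lift of $\Gamma$. The section is a finite amount of data, so the same argument applies on almost every $X_i$.
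\end{proof}

If $Y$ expands curves, $\mu$ is wgp, and $\Gamma$ contains a point $a$ generic over $k_0$, then
\begin{equation}\label{e:down}
\mu\{y:\deg g_y\Gamma\leq\deg\Gamma\}\text{ is small.}
\end{equation}
Indeed, the $N$-th power of this set lies in the proper subvariety of tuples with $(y_1,\dots,y_N,a)\notin U$.

\section{From curves to points}\label{s:near}
We first equip any finite set with a notion of nearness which all maps of bounded degree partly preserve. We use radial isotropic position, due to Barthe \cite{Ba} and Forster \cite{Fo}, in place of a cell decomposition.

\begin{lemma}\label{l:near}
Let $A\subseteq\P^e(\C)$ be finite and $1<m\leq|A|$. There is $\kappa:A^2\to[0,1]$, with $\sum_{a'}\kappa(a,a')\leq2m$ for all $a$, such that the following holds. If $E\subseteq A$ and $g:E\to A$ is an injection which, like its inverse, is given by forms of degree at most $d$, then
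\[\sum_{a,a'\in E}\kappa(a,a')\kappa(ga,ga')\geq\frac{c\,m|E|^2}{|A|\log^2|A|},\qquad c=c(d,e)>0.\]
\end{lemma}
\begin{proof}
Work in an affine chart containing $A$. Let $r_t(B)$ be the dimension of the space of polynomials of degree at most $t$ restricted to $B$. The standard monomials of $B$ for a graded order are closed under division. Dividing exponents by $3(d+1)$ and rounding down therefore gives $r_{(d+1)t}(B)\leq Cr_{\lfloor t/2\rfloor}(B)$.

For $t=0,1,2,4,\dots$, let $B_t\subseteq A$ minimise $mr_t(B)-|B|$, with $B_0=A$. Then $r_t(B_t)\leq|A|/m$, while $r_t(B)\geq|B|/m$ for all $B\subseteq A\setminus B_t$. Also $B_t=\emptyset$ for $t\geq|A|$. Let $A_t$ be the set of $a$ for which $t$ is the first index with $a\notin B_t$. These $O(\log|A|)$ sets partition $A$, and
\begin{equation}\label{e:rank}
r_{(d+1)t}(A_t)\leq C|A|/m.
\end{equation}

Represent evaluation at $a\in A_t$, in degree $t$, by $e_a\in\C^{r_t(A_t)}$. By Edmonds' description of the matroid polytope \cite{Ed}, the constant vector $1/m$ is dominated by a point of the convex hull of the indicator vectors of bases $I\subseteq A_t$. For $w\in\R^{A_t}$ let $\Sigma=\sum\exp(w_a)e_ae_a^*$. The gradient of
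\[\log\det\Sigma=\log\textstyle\sum_I|\det e_I|^2\exp\big(\sum_{a\in I}w_a\big)\]
has dense image in this convex hull. Its $a$-th coordinate is $\|u_a\|^2$, where $u_a=\exp(w_a/2)\Sigma^{-1/2}e_a$. So we can arrange $\|u_a\|^2\geq1/2m$ for all $a$. As $\sum u_au_a^*=1$, the unit vectors $v_a=u_a/\|u_a\|$ satisfy $\sum v_av_a^*\leq2m$. Put $\kappa(a,a')=|\langle v_a,v_{a'}\rangle|^2$ when $a,a'$ lie in the same $A_t$, and $\kappa=0$ otherwise.

Let $E'=\{a\in E\cap A_t:ga\in A_{t'}\}$. Exchanging $g$ and $g^{-1}$ if necessary, assume $t\geq t'$. Up to a scalar, $v_a\otimes v_{ga}$ is a polynomial in $a$ of degree at most $(d+1)t$. So by \eqref{e:rank}, the Gram matrix of these unit vectors, for $a\in E'$, has rank at most $C|A|/m$. Its trace is $|E'|$, so the squared moduli of its entries sum to at least $m|E'|^2/(C|A|)$. Sum over $t,t'$ and use Cauchy-Schwarz.
\end{proof}

\begin{proposition}\label{p:nonalg}
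Let $Y$ be a symmetric family which expands curves. Let $\mu$ be a wgp measure, invariant under the involution, with $\pi(\mu)$ positive semidefinite. Then neither (G) nor (P) holds.
\end{proposition}
\begin{proof}
For (G), choose countable subfields $k_i\subseteq\C$ over which $X_i$, $Y_i$ and the points of $\supp\mu_i$ are defined, and whose ultraproduct contains $k_0$. Choose $a=(a_i)$ with $a_i$ generic over $k_i$, and a curve $\Gamma\ni a$. On the group generated by the support, consider the transitions $\gamma\mapsto g\gamma$ with $\deg g\gamma\Gamma\leq\deg\gamma\Gamma$. By \eqref{e:down} and Schur's test, they form a matrix of small norm. By symmetry, $\lambda(\mu)$ is bounded entrywise by this matrix plus its transpose. So (G) fails.

Now suppose (P) holds. Write $g_y$ using forms in $x$ with coefficients polynomial in $y$. Choose a dense open subset of $Y\times X$ over $k_0$, stable under $(y,x)\mapsto(\bar y,g_yx)$, on which these forms do not all vanish and $g_y$ is a local isomorphism. Call its points \emph{regular}.

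The number $\langle\pi(\mu)\xi,\xi\rangle$ is very large. Discard the values of $\xi$ below $M^{-\ell}$, and split the rest into $O(\ell\log M)$ dyadic levels. By Remark~\ref{r:delete}, a union $A$ of two levels satisfies
\[\E|A_y|\geq\alpha|A|,\qquad A_y:=\{a\in A:(y,a)\text{ is regular},\ g_ya\in A\},\]
with $\alpha$ very large. For $a,a'\in A$, the mass of $\{y:g_ya=a'\}$ is small, as the family is not constant. Hence $1/|A|$ is small.

Let $P$ be the transition matrix, by regular steps, on the irreducible curves meeting $A$. By \eqref{e:down}, exactly as for (G), we have $\|P\|\leq M^{-\theta}$ for a standard $\theta>0$. Put
\[L=2\lceil5/\theta\rceil\ell,\qquad j=4L\dim Y,\qquad m=M^{\theta'},\]
where the standard $\theta'>0$ is chosen so that $m\leq|A|$ and $m^j\leq M^{\theta L/10}$. We estimate in two ways the probability that a word of length $L$ takes prescribed values at $j$ nearby points.

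\emph{Bad tuples.} For $(w,w')\in W_0:=Y^L\times Y^L$, let $\Phi(w,w',x)=0$ be the equations saying that the composed forms for $g_w$ and $g_{w'}$ are proportional at $x$. Their degrees, and that of $W_0$, are at most $D=C^L$ for a constant $C$. By \eqref{e:ell}, $D=M^{o(1)}$. For $W\subseteq W_0$, let $Z(W)=\{x\in X:\Phi(\cdot,x)=0\text{ on }W\}$.

A \emph{chain} for $\bar a\in A^j$ is a sequence $W_0\supseteq\dots\supseteq W_j$, where $W_i$ is an irreducible component of $W_{i-1}\cap\{\Phi(\cdot,a_i)=0\}$. An index $i$ is \emph{stationary} if $W_i=W_{i-1}$, that is, if $a_i\in Z(W_{i-1})$. At most $\dim W_0=j/2$ indices are not stationary. By Bézout's theorem, $\bar a$ has at most $D^{O(j)}$ chains, and each $Z(W)$ has at most $D^{O(1)}$ isolated points.

Call $\bar a$ \emph{bad} if it has a chain in which $a_i$ is isolated in $Z(W_{i-1})$ for every stationary $i$. Take $\kappa$ from Lemma~\ref{l:near}. A bad tuple is specified by its non-stationary indices and their points, then a chain for that subtuple, and then the isolated points. So for each $a_0\in A$,
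\begin{equation}\label{e:bad}
\sum_{\bar a\text{ bad}}\ \prod_{i=1}^j\kappa(a_0,a_i)\leq m^{j/2}D^{O(j)}.
\end{equation}

\emph{Lower bound.} Let $\Xi(a_0,\bar a)=\prod_i\kappa(a_0,a_i)$ if $\bar a$ is not bad, and $0$ otherwise. Then $\|\Xi\|_2^2\leq\|\Xi\|_1\leq|A|(2m)^j$. Let $T$ be the average of the diagonal actions of the $g_y$ restricted to $A_y^{j+1}$. It is a symmetric matrix. By Lemma~\ref{l:near}, Hölder's inequality and \eqref{e:bad},
\[\langle T\Xi,\Xi\rangle\geq\E\,|A_y|\Big(\frac{cm|A_y|}{|A|\log^2|A|}\Big)^j-2|A|m^{j/2}D^{O(j)}\geq|A|(2m)^j\alpha_1^j\]
with $\alpha_1$ very large. Since $L$ is even, $\langle T^L\Xi,\Xi\rangle\geq|A|(2m)^j\alpha_1^{jL}$. Divide by $\|\Xi\|_1^2$. We find a tuple $\bar a$ which is not bad, and a tuple $\bar b$, such that the set $\mathcal W$ of words carrying $\bar a$ to $\bar b$ by regular steps within $A$ has mass
\[p\geq\frac{\alpha_1^{jL}}{|A|(2m)^j}\geq M^{-\theta L/4}.\]
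Here we used $|A|\leq M^\ell\leq M^{\theta L/10}$, and that $\alpha_1^j$ is large because $j=O(\ell)$.

\emph{Upper bound.} For each chain for $\bar a$, choose a stationary index $i$ and an irreducible curve $\Gamma\subseteq Z(W_{i-1})$ through $a_i$. Every $(w,w')\in\mathcal W^2$ lies in the last term of some chain, and then $g_w\Gamma=g_{w'}\Gamma$ for the chosen curve. All intermediate images of $\Gamma$ meet $A$. Hence
\[p^2\leq D^{O(j)}\|P^L\|^2\leq M^{-2\theta L+o(L)},\]
contradicting the lower bound.
\end{proof}

\section{$\Bir(X)$}\label{s:main}

\begin{theorem}\label{t:main}
If $(Y,\mu)$ is a non-expanding family on an $n$-dimensional variety $X$ over $\K$, then $G=G(Y)$ is solvable of derived length at most $2n$.
\end{theorem}
\begin{proof}
Replace $Y$ by the family $g_y^{-1}g_{y'}$, with the product measure. This is symmetric, non-expanding and generates $G$, and its operators are positive semidefinite. So each $Y^m$ is non-expanding.

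By Lemma~\ref{l:comm}, the family $c(g_1,\dots,g_4)$ with $g_i$ from $Y^m$ is non-expanding too. Its members lie in $[G,G]$, and $c(1,1,g_3,g_4)=g_4^{-1}g_3^{-1}g_4g_3$. Iterating, we obtain:
\begin{itemize}
\item[$(*)$] every finite subset of the derived subgroup $G^{(s)}$ lies in $G(Y')$, for some non-expanding family $Y'$ over $k_0$ with members in $G^{(s)}$.
\end{itemize}

We induct on $n$. Suppose first that $G$ is not primitive. Taking the relative algebraic closure of an invariant subfield, we get an equivariant dominant map $X\dashrightarrow B$ with irreducible general fibres and $0<n':=\dim B<n$. We may take it over $k_0$, as $k_0$ is an elementary subfield of $\K$.

After shrinking $Y$, the induced family on $B$ is non-expanding. For (G), this holds because the norm does not decrease under homomorphisms. For (P), use Remark~\ref{r:delete} and the vector $b\mapsto\|\xi|_{X_b}\|$. By induction and Remark~\ref{r:laws}, $G^{(2n')}$ acts trivially on $B$.

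Let $Y'$ be as in $(*)$ with $s=2n'$. Then $Y'$, suitably shrunk, is non-expanding on some fibre $X_b$ with $b$ generic over $k_0$. For (G), choose $b_i$ generic over fields $k_i$ as in the proof of Proposition~\ref{p:nonalg}. Restriction to the fibre is then injective on the group generated by the support. For (P), Remark~\ref{r:delete} splits the operator as a direct sum over the fibres. Some $\xi|_{X_b}$ is therefore a witness, over the algebraic closure of $k_0(b)$.

By induction, the laws for derived length $2(n-n')$ hold for $Y'$ on $X_b$. As $b$ is generic, they hold on $X$. By $(*)$, $G$ has derived length at most $2n$.

Now suppose that $G$ is primitive. By Corollary~\ref{c:curves} and Proposition~\ref{p:nonalg}, it is algebraic. We may assume $G\neq1$. Then $G$ has no non-constant invariant function, so by \cite{Weil,Ro} the variety $X$ is equivariantly birational over $k_0$ to a faithful homogeneous space $G/J$. For large $m$ the map $Y^m\to G$ is dominant, so the image measure is wgp. If $G$ were not solvable, Corollary~\ref{c:alg}, applied to $G$ and to $G/J$, would contradict (G) and (P) respectively.

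So $G$ is solvable, and we are done if it is an abelian variety. Otherwise its largest connected affine subgroup $G_{\rm aff}$ has a connected normal subgroup of dimension one. This is normal in $G=G_{\rm aff}Z(G)$, and its invariants have transcendence degree $n-1$ \cite{Ro}. By primitivity $n=1$. Then $G$ is a connected solvable subgroup of $\mathrm{PGL}_2$, and has derived length at most $2$.
\end{proof}

\section{Finitary consequences}

\begin{lemma}\label{l:extract}
Let $\mu_i$ be finitely supported probability measures on the maps of degree at most $d$, with $\beta(\mu_i)\leq1/M_i$, and suppose $M=(M_i)$ is infinite. Then the ultraproduct $\mu$ has a restriction of large mass which, once normalised, comes from a wgp measure on a family. No family obtained in this way is non-expanding.
\end{lemma}
\begin{proof}
Lift $\mu$ to the constructible set of mutually inverse pairs of tuples of forms of degree at most $d$. Take an irreducible subvariety over $\K$ of least dimension among those of large mass. A dense open subset $Y$ of it is a family, and the conditional measure on $Y$ is wgp.

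If such a family were non-expanding, Theorem~\ref{t:main} and Remark~\ref{r:laws} would show that $G(Y_i)$ has derived length at most $2n$ for almost all $i$. The members of $Y_i$ lie in one coset of $G(Y_i)$. So their mass would be at most $1/M$, which is small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:gap}]
The lower bound holds because solvable groups are amenable. If the upper bound fails, take $\mu_i$ with $\|\lambda(\mu_i)\|>i\beta(\mu_i)^{1/i}$. Then $M=\beta(\mu)^{-1/2}$ is infinite and $\|\lambda(\mu)\|$ is large. Take $\ell=1$.

Choose unit vectors $\xi,\xi'\geq0$ with $\alpha=\langle\lambda(\mu)\xi,\xi'\rangle$ large. The elements $g$ with $\langle\lambda(g)\xi,\xi'\rangle\geq\alpha/2$ have mass at least $\alpha/2$. Conditioning on them gives a measure with $\beta\leq1/M$, all of whose normalised restrictions have norm at least $\alpha/2$. So the family given by Lemma~\ref{l:extract} satisfies (G), a contradiction.
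\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:growth}]
Let $\mu$ be uniform on $F$. The function $\lambda(\mu)1_B$ has sum $|B|$ and support $FB$. By Cauchy-Schwarz, $|B|^2\leq|FB|\,\|\lambda(\mu)\|^2|B|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:points}]
Take the ultraproduct of counterexamples with $C\to\infty$ and $\eta\to0$. By (ii) we have $|A|\geq M$. By (iii), $M$ is infinite and $\ell=\lceil\log|A|/\log M\rceil$ satisfies \eqref{e:ell}. Failure of the conclusion implies that $|A|/|F*A|$ is very large.

Apply Lemma~\ref{l:extract} to the uniform measure on $F$, obtaining $(Y,\mu)$ with $Y$ defined over some $k_0$. By saturation, one internal hypersurface $V\not\supseteq X$ of degree at most $C$ contains all of the countably many proper subvarieties of $X$ over $k_0$. So $A'=A\setminus V$ consists of generic points, and $|A'|\geq|A|/2$ by (ii).

For each $a\in A'$, the map $g_y$ is a local isomorphism at $a$ except for a set of $y$ of small mass. Hence $\pi(\mu)1_{A'}$ has sum at least $|A'|/2$ on $F*A$, and
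\[\frac{\|\pi(\mu)1_{A'}\|^2}{|A'|}\geq\frac{|A'|}{4|F*A|}.\]
The right side is very large, so (P) holds. This contradicts Lemma~\ref{l:extract}.
\end{proof}

\end{document}
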